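\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\DeclareMathOperator*{\osc}{osc}

\title{H\"older estimates for bounded minimizers \\ with no gap or doubling condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bounded scalar minimizers of $\int F(\grad u)$, where $F$ is convex
and satisfies a weak form of the $\nabla_2$ condition. If $F$ has polynomial
growth, we show that they are H\"older continuous, however far apart the lower
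and upper growth exponents are. No ellipticity, doubling or symmetry is
assumed. For even $\nabla_2$ integrands of arbitrary growth, we show that
bounded quasiminimizers with constant close to one are continuous.
\end{abstract}

\section{Introduction}

By De Giorgi's theorem \cite{dg,gg}, the local minimizers of
$\int F(\grad u)$ are H\"older continuous when $F$ is comparable to a power.
When $F$ only lies between two powers $|\xi|^p$ and $|\xi|^q$ with a large gap
$q-p$, minimizers may be unbounded \cite{giaquinta,marcellini}. It is natural
to ask whether this is the only obstruction: \emph{is a bounded minimizer
continuous, whatever the gap?} The answers we know of in the literature need
either a bound on the gap or a special structure of $F$. We answer the question
affirmatively for all convex integrands of polynomial growth that satisfy the
$\nabla_2$ condition, and for a somewhat larger class.

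Two difficulties stand in the way. The sublevel sets of $F$ change shape with
the level, so the Caccioppoli inequalities for different truncations of $u$ live
on incomparable domains, and De Giorgi's iteration does not close. Moreover, $F$
may have corners and flat pieces, and $F(2\xi)$ may be much larger than
$F(\xi)$, so there is nothing to gain by differentiating the equation.

Our main tool is a measure estimate for the set where $u$ stays away from its
lower envelope by cones with slopes in $\{F\le\tau\}$. This envelope is an
infimum of translates of $u$, hence a superminimizer. Using each of the two
functions as a competitor for the other gives two inequalities that almost
cancel. What remains says that $F(\grad u)$ is much larger than $\tau$ only on a
small fraction of that set. The same set for a steeper envelope must then be
much smaller. After finitely many steps, it is so small that a maximum principle
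applies.

\paragraph{Main results.} Throughout, $n\ge2$, $\Omega\subset\R^n$ is open, and
\[
F\colon\R^n\to[0,\infty)\ \text{ is convex},\qquad F(0)=0,\qquad
\lim_{|\xi|\to\infty}F(\xi)/|\xi|=\infty .
\]
The normalization at the origin costs nothing for minimizers, since we can
subtract an affine function from $F$. A function $u\in W^{1,1}_{loc}(\Omega)$
with $F(\grad u)\in L^1_{loc}(\Omega)$ is a \emph{$(Q,\nu)$-quasiminimizer} if
\[
\int_{\{w\ne0\}}F(\grad u)\le\int_{\{w\ne0\}}\big(Q\,F(\grad u+\grad w)+\nu\big)
\]
for all $w\in W^{1,1}(\Omega)$ with compact support. It is a \emph{local
minimizer} if this holds with $Q=1$ and $\nu=0$.

Let $F^*\ge0$ be the Legendre transform of $F$, so that
$F^*(z)=z\cdot\xi-F(\xi)$ whenever $z\in\partial F(\xi)$. Our structural
assumption is that, for some $b\ge1$ and $\Lambda\ge1$,
\begin{equation}\label{e:H}\tag{H}
F(\xi)\le\Lambda\big(1+F^*(z)\big)^b\qquad\text{for all }\xi\in\R^n
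\text{ and }z\in\partial F(\xi).
\end{equation}
For $b=1$, this is the $\nabla_2$ condition at infinity: $z\cdot\xi\ge aF(\xi)$
for some $a>1$ and all large $\xi$. For $b>1$ it is weaker. Condition
\eqref{e:H} is preserved by sums and puts no upper bound on the growth of $F$.

\begin{thm}[H\"older estimate]\label{t:holder}
Let $1\le p\le q<\infty$ and $\Gamma\ge1$. Assume that
\begin{equation}\label{e:pq}
\Gamma^{-1}|\xi|^p-\Gamma\le F(\xi)\le\Gamma(1+|\xi|^q)
\qquad\text{for all }\xi\in\R^n,
\end{equation}
and that \eqref{e:H} holds with $b<1+\frac p{nq}$. Then every locally bounded
local minimizer $u$ belongs to $C^\alpha_{loc}(\Omega)$, where $\alpha>0$
depends on $n,p,q$ and $b$ only. If $B_{5r}(x_0)\Subset\Omega$, then
$[u]_{C^\alpha(B_r(x_0))}$ is bounded in terms of $n,p,q,b,\Lambda,\Gamma,r$ and
$\|u\|_{L^\infty(B_{5r}(x_0))}$.
\end{thm}

\begin{remark}
The value $b=1$ is allowed for all $p$ and $q$. The theorem applies, for
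instance, to
\[
|\xi|^2+(\xi_1^2-\xi_2)_+^m\quad(m>2)\qquad\text{and}\qquad
|\xi|\log(1+|\xi|)+|\xi_n|^q\quad(q>1).
\]
The first integrand satisfies \eqref{e:H} with $b=1$, and is neither even nor
doubling. The second fails $\nabla_2$, but satisfies \eqref{e:H} for every
$b>1$. The boundedness of $u$ cannot be dropped, because the integrands in
\cite{giaquinta,marcellini} satisfy \eqref{e:H} with $b=1$.
\end{remark}

For even integrands we can remove the upper growth condition and allow
perturbations.

\begin{thm}[Continuity of quasiminimizers]\label{t:quasi}
Assume that $F$ is even and satisfies \eqref{e:H} with $b=1$. There is $Q_0>1$,
depending on $n$ and $\Lambda$ only, such that every locally bounded
$(Q_0,\nu)$-quasiminimizer is continuous, for any $\nu\ge0$.
\end{thm}

This covers $|\xi|^2+e^{(\xi_1-\xi_2)^2}-1$, as well as Carath\'eodory
integrands $f(x,u,\xi)$ with $F\le f\le Q_0F+\nu$. In particular, let
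$1<p_1\le\dots\le p_n$ be arbitrary. Then bounded local minimizers of
\begin{equation}\label{e:aniso}
\int\sum_{i=1}^na_i(x)|\partial_iu|^{p_i}
\end{equation}
are continuous if the $a_i$ are positive and continuous, or merely measurable
with $0<\sup a_i\le Q_0\inf a_i<\infty$. Here $Q_0$ depends only on $n$ and
$p_1$, since we can take $\Lambda=\max(1,1/(p_1-1))$.

Unlike Theorem~\ref{t:holder}, Theorem~\ref{t:quasi} does not extend to any
$b>1$.

\begin{prop}\label{p:example}
Let $n=2$ and $F(\xi)=|\xi|\log(1+|\xi|)$. For every $Q>1$, there is a bounded
discontinuous $(Q,0)$-quasiminimizer in a disc.
\end{prop}

We make no claim about integrands that violate \eqref{e:H}, and we do not claim
that the bound on $b$ in Theorem~\ref{t:holder} is optimal. Our results also
leave out non-even integrands of superpolynomial growth, and measurable
coefficients with large oscillation.

\paragraph{Known results.} Under $(p,q)$-bounds on $D^2F$, Marcellini
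\cite{marcellini} proved Lipschitz regularity for $q/p$ close to one. The range
was enlarged by Bella and Sch\"affner \cite{bs}; see \cite{ept} for general
growth. Hirsch and Sch\"affner \cite{hs} showed that minimizers are locally
bounded in the optimal range $\frac1p-\frac1q\le\frac1{n-1}$. Boundedness under
Orlicz growth is treated in \cite{cianchi,cs}.

For minimizers that are assumed to be bounded, the gap can be taken independent
of the dimension. Choe \cite{choe} treated $q<p+1$. Higher differentiability
holds for $q\le p+2$ \cite{ckp}, and Lipschitz regularity for $q<p+2$ and
$p\ge2$ \cite{at}. The results closest to ours are those of Bousquet and Brasco
\cite{bb}, who remove the gap altogether for the orthotropic integrand
$\sum|\xi_i|^{p_i}$ with $p_i\ge2$; see \cite{los} for orthotropic integrands of
general growth. These works obtain more regularity than we do, but they
differentiate the equation and rely on ellipticity or on separation of
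variables. For \eqref{e:aniso} with measurable coefficients, H\"older continuity
was proved for special configurations of the exponents in \cite{ls,lsv}.

Comparison with translates and with cones is classical in the Dirichlet problem
for a general convex $F$ \cite{stampacchia,mt,cellina,bousquet}. There it
carries a modulus of continuity from the boundary to the interior, whereas we
have no information on the boundary. Measuring the set where a solution is
touched from below by translates of one function is a technique from equations
in non-divergence form \cite{cabre,savin}, used with steep functions in
\cite{is}. Those papers estimate the measure with the area formula, and we do it
by comparing energies. The regularization in Section~\ref{s:approx} is of a
standard type, see \cite{elm}.

\paragraph{Organization of the paper.} Section~\ref{s:pre} collects some
elementary facts and introduces the envelopes. Section~\ref{s:main} contains the
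measure estimate. In Section~\ref{s:lip}, we iterate it to obtain a Lipschitz
estimate with a small additive error. Theorems~\ref{t:holder} and \ref{t:quasi}
are proved in Sections~\ref{s:holder} and \ref{s:quasi}, and
Proposition~\ref{p:example} in Section~\ref{s:example}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation and scaling}

We write $C_n$ for constants that depend on the dimension only. For a compact
convex set $K$, let $\sigma_K(x)=\max_{\xi\in K}\xi\cdot x$. For $\tau>0$, let
$K_\tau=\{F\le\tau\}$ and $\sigma_\tau=\sigma_{K_\tau}$. By convexity,
$K_\tau\subset\tau K_1$ for $\tau\ge1$, and
\begin{equation}\label{e:coercive}
|\xi|\le L\big(1+F(\xi)/\tau\big)\quad\text{for all $\xi$, whenever }
K_\tau\subset\overline{B_L}.
\end{equation}
We recall that $v\mapsto\int F(\grad v)$ is lower semicontinuous on $W^{1,1}$
with respect to $L^1$ convergence.

Given $\kappa>0$, we call $u\in W^{1,1}_{loc}(\Omega)$ a
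\emph{$\kappa$-minimizer} if $F(\grad u)\in L^1_{loc}(\Omega)$ and
\begin{equation}\label{e:kappa}
\int_{\{w\ne0\}}F(\grad u)\le\int_{\{w\ne0\}}F(\grad u+\grad w)+\kappa\int|w|
\end{equation}
for all $w\in W^{1,1}(\Omega)$ with compact support.

Let $S$ be an invertible matrix, $M>0$, $m\in\R$ and $\tau\ge1$. If $u$ is a
$(Q,\nu)$-quasiminimizer for $F$, then $\tilde u$ is a
$(Q,\nu/\tau)$-quasiminimizer for $\tilde F$, where
\begin{equation}\label{e:scaling}
\tilde u(x)=\frac{u(x_0+MS^{-T}x)-m}M,\qquad\tilde F(\xi)=\frac{F(S\xi)}\tau .
\end{equation}
We have $\tilde F^*(S^Tz/\tau)=F^*(z)/\tau$. Hence $\tilde F$ satisfies
\eqref{e:H} with the same $b$ and $\Lambda$, provided that $\tau=1$ or $b=1$.

\subsection{Two elementary lemmas}

Condition \eqref{e:H} enters the measure estimate only through the next lemma.

\begin{lemma}[Distance from a tangent plane]\label{l:convex}
Assume \eqref{e:H}. Let $s\ge1$ and $T=3\Lambda(5s)^b$. If $F^*(z)\le s$ and
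$F(\xi)\ge T$, then
\[
F(\xi)-z\cdot\xi\ge\frac{2s}TF(\xi).
\]
\end{lemma}

\begin{proof}
Let $T_0=T/2-2s$, so that $T_0\ge\Lambda(5s)^b$. Write $\xi=t\xi_0$ with
$F(\xi_0)=T_0$ and $t>1$, and set $f(r)=F(r\xi_0)$. For almost every $r\ge1$ and
any $z'\in\partial F(r\xi_0)$, condition \eqref{e:H} gives
\[
rf'(r)-f(r)=F^*(z')\ge5s-1\ge4s .
\]
Thus $(f(r)/r)'\ge4s/r^2$, and $f(r)/r\ge T_0+2s=T/2$ for $r\ge2$. It follows
that $F(\xi)\ge tT/2$ if $t\ge2$. The same is true if $t<2$, because
$F(\xi)\ge T$. Finally,
\[
z\cdot\xi\le t\big(F(\xi_0)+F^*(z)\big)\le t\Big(\frac T2-s\Big)
\le\Big(1-\frac{2s}T\Big)F(\xi).\qedhere
\]
\end{proof}

The second lemma is a form of Stampacchia's truncation argument.

\begin{lemma}\label{l:stampacchia}
Let $W\in W^{1,1}_{loc}(\Omega)$ be such that $W_+$ has compact support. Assume
that $\int_{\{W>j\}}|\grad W|\le L\,|\{W>j\}|$ for all $j\ge0$. Then
$W\le C_nL\,|\{W>0\}|^{1/n}$ almost everywhere.
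\end{lemma}

\begin{proof}
Let $g(j)=\int(W-j)_+$, so that $-g'(j)=|\{W>j\}|$ for almost every $j$. The
H\"older and Sobolev inequalities give $g(j)\le C_nL|\{W>j\}|^{1+1/n}$ for all
$j\ge0$. So $g^{1/(n+1)}$ decreases at rate at least
$(C_nL)^{-n/(n+1)}/(n+1)$ while it is positive. Therefore $g$ vanishes at
\[
j=(n+1)(C_nL)^{\frac n{n+1}}g(0)^{\frac1{n+1}}\le(n+1)C_nL|\{W>0\}|^{1/n}.
\qedhere
\]
\end{proof}

\subsection{Envelopes by cones}

Let $u\in C(B_4)$ with $0\le u\le1$, and let $K\supset\overline{B_1}$ be compact
and convex. For $x\in B_3$, we define
\begin{equation}\label{e:envelope}
u_K(x)=\inf_{x'\in B_4}\big(u(x')+\sigma_K(x-x')\big)
=\min_{|y|\le1}\big(u(x-y)+\sigma_K(y)\big).
\end{equation}
The two expressions agree because $\sigma_K(y)\ge|y|$. Clearly $0\le u_K\le u$,
and $u_K$ increases with $K$.

\begin{lemma}[The envelope is a superminimizer]\label{l:envelope}
The function $u_K$ is Lipschitz. We have $\grad u_K\in K$ almost everywhere, and
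$\grad u_K\in\partial K$ almost everywhere in $\{u_K<u\}$. If $u$ is a
$\kappa$-minimizer in $B_4$, then
\begin{equation}\label{e:super}
\int_{\{w>0\}}F(\grad u_K)\le\int_{\{w>0\}}F(\grad u_K+\grad w)+\kappa\int w
\end{equation}
for every non-negative $w\in W^{1,1}(B_3)$ with compact support.
\end{lemma}

\begin{proof}
Since $\sigma_K$ is subadditive, $u_K(x)-u_K(x')\le\sigma_K(x-x')$. So $u_K$ is
Lipschitz, with gradient in $K$. If $u_K(x)<u(x)$, the minimum in
\eqref{e:envelope} is attained at some $y\ne0$, and
$u_K(x-ty)\le u_K(x)-t\sigma_K(y)$ for small $t>0$. If $u_K$ is differentiable
at $x$, we get $\grad u_K(x)\cdot y\ge\sigma_K(y)$, hence
$\grad u_K(x)\in\partial K$.

To prove \eqref{e:super}, we may assume that its right hand side is finite. Let
$(y_j)$ be dense in $\overline{B_1}$. The functions
$v_j=u(\cdot-y_j)+\sigma_K(y_j)$ are $\kappa$-minimizers in $B_3$, and
$\inf_jv_j=u_K$. Define
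\[
m_0=u_K+w,\qquad m_j=\min(m_{j-1},v_j),\qquad
w_j=m_{j-1}-m_j=(m_{j-1}-v_j)_+ .
\]
Then $m_j$ decreases to $u_K$ and $\sum_jw_j=w$. In particular, $w_j$ has compact
support. On $\{w_j>0\}$ we have $m_j=v_j$ and $m_{j-1}=v_j+w_j$. Almost
everywhere else, $\grad m_j=\grad m_{j-1}$. Thus \eqref{e:kappa} for $v_j$,
tested with $w_j$, gives
\[
\int_{B_3}F(\grad m_j)\le\int_{B_3}F(\grad m_{j-1})+\kappa\int w_j .
\]
Summing over $j$ and using lower semicontinuity, we obtain
$\int_{B_3}F(\grad u_K)\le\int_{B_3}F(\grad m_0)+\kappa\int w$. This is
\eqref{e:super}.
\end{proof}

\section{The measure estimate}\label{s:main}

In this section, $F$ satisfies \eqref{e:H} and $u$ is a continuous
$\kappa$-minimizer in $B_4$ with $0\le u\le1$. We abbreviate $u_{K_\tau}$ to
$u_\tau$. We localize with the function $\phi(x)=(|x|-1)_+$, and set
\[
A(\tau,k)=\{x\in B_3:\ u(x)-u_\tau(x)>\phi(x)+k\}\qquad\text{for }k\ge0 .
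\]
Note that $A(\tau,k)\subset B_2$. The parameters $\tau$, $\eta$ and $\rho$ are
assumed to satisfy
\begin{equation}\label{e:parameters}
\tau\ge1,\qquad\frac1\rho\le\eta\le\frac12,\qquad
\overline{B_\rho}\subset K_\tau,\qquad\kappa\le\frac\tau\rho .
\end{equation}

\begin{lemma}[Decay of the separation set]\label{l:measure}
Assume \eqref{e:parameters} and let $\tau'=6\Lambda(5\tau/\eta)^b$. Then, for
every $k\ge0$,
\[
|A(\tau',k+2\eta)|\le\frac4\rho\,|A(\tau,k)| .
\]
\end{lemma}

\begin{remark}
The factor $4/\rho$ involves only the inner radius of $K_\tau$. It does not
depend on the shape of this set, or on how fast $F$ grows outside it.
\end{remark}

\begin{proof}
Let $s=\tau/\eta$ and $T=3\Lambda(5s)^b$, so that $\tau'=2T$ and
$\kappa\le s/\rho$.

\paragraph{Step 1. An envelope with some room around its gradient.}
Since $F$ need not be doubling, we have no control on $\partial F$ at the
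boundary of $K_\tau$. We therefore shrink this set slightly, and let
$v=u_{(1-\eta)K_\tau}$. This is allowed because $(1-\eta)\rho\ge1$. Since
$u\ge0$, we have $(1-\eta)u_\tau\le v\le u_\tau$. In particular,
$v\ge u_\tau-\eta$. Define
\begin{equation}\label{e:W}
W=u-v-\phi-k-\eta,\qquad w=W_+,\qquad E=\{W>0\}\subset A(\tau,k).
\end{equation}
The function $w$ is supported in $\overline{B_2}$, and $0\le w\le1$.

At almost every point, $\grad v+\eta\zeta\in K_\tau$ for all $\zeta\in K_\tau$.
Hence any $z\in\partial F(\grad v)$ satisfies $z\cdot\zeta\le s$ for all
$\zeta\in K_\tau$. Taking $\zeta=\grad v$, and then $\zeta\in\overline{B_\rho}$,
we get
\begin{equation}\label{e:flux}
F^*(z)\le s\qquad\text{and}\qquad|z|\le s/\rho .
\end{equation}
If $|e|\le1$, then $\grad v+e$ lies on the segment from $\grad v$ to
$\grad v+\eta\rho e\in K_\tau$. By convexity,
\begin{equation}\label{e:room}
\grad v+e\in K_\tau\qquad\text{and}\qquad F(\grad v+e)\le F(\grad v)+s/\rho .
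\end{equation}

\paragraph{Step 2. Lowering $u$ and raising $v$.}
We test \eqref{e:kappa} with $-w$. On $E$, we have
$\grad u-\grad w=\grad v+\grad\phi$, so \eqref{e:room} yields
\begin{equation}\label{e:lower}
\int_EF(\grad u)\le\int_EF(\grad v)+\frac{2s}\rho|E| .
\end{equation}
Next, we test \eqref{e:super} for $v$ with $tw$, where $0<t\le1/2$. On $E$,
\[
\grad v+t\grad w=t\grad u+(1-t)\Big(\grad v-\frac t{1-t}\grad\phi\Big),
\]
so $F(\grad v+t\grad w)\le F(\grad u)+\tau$ is integrable. As $t\downarrow0$,
the quotients $\big(F(\grad v+t\grad w)-F(\grad v)\big)/t$ decrease to
\[
G=\max_{z\in\partial F(\grad v)}z\cdot\grad w .
\]
By monotone convergence,
\begin{equation}\label{e:raise}
\int_EG\ge-\kappa|E|\ge-\frac s\rho|E| .
\end{equation}

\paragraph{Step 3. Little energy sits above the level $T$.}
At almost every point of $E$, take $z$ that achieves the maximum in the
definition of $G$. Then
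\[
F(\grad u)-F(\grad v)-G
=\big[F(\grad u)-z\cdot\grad u+F^*(z)\big]+z\cdot\grad\phi .
\]
The bracket is always non-negative. By \eqref{e:flux} and Lemma~\ref{l:convex},
it is at least $\frac{2s}TF(\grad u)$ wherever $F(\grad u)\ge T$. The last term
is at least $-s/\rho$. Integrating over $E$ and using \eqref{e:lower} and
\eqref{e:raise}, we find
\[
\frac{2s}T\int_{E\cap\{F(\grad u)\ge T\}}F(\grad u)\le\frac{4s}\rho|E| .
\]
Consequently, for every measurable set $E'\subset E$,
\begin{equation}\label{e:excess}
\int_{E'}F(\grad u)\le T|E'|+\frac{2T}\rho|E| .
\end{equation}

\paragraph{Step 4. Raising the steeper envelope.}
Define
\[
w'=\Big(\big(1-\tfrac1\rho\big)u-u_{\tau'}-\phi-k-\eta\Big)_+,
\qquad E'=\{w'>0\}.
\]
Since $u_{\tau'}\ge v$ and $0\le u/\rho\le\eta$, we have
$A(\tau',k+2\eta)\subset E'\subset E$. On $E'$ we have $u_{\tau'}<u$, so
$F(\grad u_{\tau'})=\tau'=2T$ almost everywhere there, by
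Lemma~\ref{l:envelope}. Also on $E'$,
\[
F(\grad u_{\tau'}+\grad w')
=F\Big(\big(1-\tfrac1\rho\big)\grad u+\tfrac1\rho(-\rho\grad\phi)\Big)
\le F(\grad u)+\frac\tau\rho .
\]
We test \eqref{e:super} for $u_{\tau'}$ with $w'$, and use \eqref{e:excess}:
\[
2T|E'|\le\int_{E'}F(\grad u)+\frac{2\tau}\rho|E'|
\le T|E'|+\frac{2T}\rho|E|+\frac{2\tau}\rho|E'| .
\]
Since $2\tau/\rho\le\tau\le T/2$, we conclude that $|E'|\le4|E|/\rho$.
\end{proof}

The next lemma turns smallness in measure into a pointwise bound.

\begin{lemma}[Maximum principle]\label{l:max}
Assume \eqref{e:parameters} and $K_\tau\subset\overline{B_L}$. Then, for every
$k\ge0$,
\[
u-u_\tau\le k+\eta+C_nL\,|A(\tau,k)|^{1/n}\qquad\text{in }B_1 .
\]
\end{lemma}

\begin{proof}
Let $v$ and $W$ be as in \eqref{e:W}, and let $j\ge0$. Testing \eqref{e:kappa}
with $-(W-j)_+$ and using \eqref{e:room}, we get
\[
\int_{\{W>j\}}F(\grad u)\le(\tau+\kappa)|\{W>j\}|\le2\tau|\{W>j\}| .
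\]
By \eqref{e:coercive}, and since $|\grad v+\grad\phi|\le L$, this gives
$\int_{\{W>j\}}|\grad W|\le4L|\{W>j\}|$. Lemma~\ref{l:stampacchia} yields
$W\le C_nL|A(\tau,k)|^{1/n}$. The claim follows because $v\le u_\tau$ and
$\phi=0$ in $B_1$.
\end{proof}

\section{A Lipschitz estimate up to a small error}\label{s:lip}

We still assume \eqref{e:H}. Fix $\eta\in(0,1/2]$, $\tau_0\ge1$ and an integer
$N\ge1$, and define
\[
\tau_{i+1}=6\Lambda(5\tau_i/\eta)^b .
\]
Suppose that $\rho_0,\dots,\rho_N$ and $L$ satisfy
\begin{equation}\label{e:admissible}
\rho_i\ge1/\eta,\qquad F<\tau_i\ \text{ on }\overline{B_{\rho_i}},\qquad
K_{\tau_N}\subset\overline{B_L}.
\end{equation}
For a sufficiently large dimensional constant $C_n$, we set
\begin{equation}\label{e:eps}
\kappa=\min_{0\le i\le N}\frac{\tau_i}{\rho_i},\qquad
\eps=(2N+1)\eta+C_nL\prod_{i=0}^{N-1}\Big(\frac4{\rho_i}\Big)^{1/n}.
\end{equation}

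\subsection{Continuous functions}

\begin{cor}\label{c:continuous}
If $u$ is a continuous $\kappa$-minimizer in $B_4$ with $0\le u\le1$, then
\[
u(x)-u(y)\le\sigma_{\tau_N}(x-y)+\eps\qquad\text{for all }x,y\in B_1 .
\]
\end{cor}

\begin{proof}
Each triple $(\tau_i,\eta,\rho_i)$ satisfies \eqref{e:parameters}. Applying
Lemma~\ref{l:measure} $N$ times, we get
$|A(\tau_N,2N\eta)|\le|B_2|\prod_{i<N}(4/\rho_i)$. By Lemma~\ref{l:max},
$u\le u_{\tau_N}+\eps$ in $B_1$. It remains to recall \eqref{e:envelope}.
\end{proof}

\subsection{Removing the continuity assumption}\label{s:approx}

Minimizers need not be unique, so we include a penalization in the approximation
in order to recover the given function.

\begin{prop}\label{p:approx}
Let $u\in W^{1,1}(B_5)$ satisfy $0\le u\le1$ and $F(\grad u)\in L^1(B_5)$. Then
there is $\bar u\in u+W^{1,1}_0(B_4)$, with $0\le\bar u\le1$, such that
\begin{gather}
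\int_{B_4}F(\grad\bar u)+\kappa\int_{B_4}|\bar u-u|\le\int_{B_4}F(\grad u),
\label{e:energy}\\
\bar u(x)-\bar u(y)\le\sigma_{\tau_N}(x-y)+\eps\qquad
\text{for almost every }(x,y)\in B_1\times B_1 .\label{e:twopoint}
\end{gather}
\end{prop}

\begin{proof}
Let $g_m$ be the mollification of $u$ at scale $1/m$. Choose positive numbers
$\delta_m\to0$ such that $\delta_m\int_{B_4}|\grad g_m|^{n+1}\to0$, and let
$F_m(\xi)=F(\xi)+\delta_m|\xi|^{n+1}$. By Jensen's inequality,
\begin{equation}\label{e:jensen}
\limsup_{m\to\infty}\int_{B_4}F_m(\grad g_m)\le\int_{B_4}F(\grad u).
\end{equation}
Passing from $F$ to $F_m$ adds $Y=\delta_m|\xi|^{n+1}$ to $F(\xi)$, and adds
$nY$ to $z\cdot\xi-F(\xi)$. Since $(1+X+nY)^b\ge(1+X)^b+Y$ for $X\ge0$, the
integrand $F_m$ satisfies \eqref{e:H} with the same constants. Its sublevel sets
are contained in those of $F$, and for large $m$ it also satisfies
\eqref{e:admissible}.

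Let $v_m$ minimize $\int_{B_4}\big(F_m(\grad v)+\kappa|v-u|\big)$ over
$v\in g_m+W^{1,n+1}_0(B_4)$. Truncation does not increase this functional, so we
may take $0\le v_m\le1$. The function $v_m$ is continuous by Morrey's embedding.
It is a $\kappa$-minimizer for $F_m$, by the triangle inequality and because
every competitor with finite energy lies in $W^{1,n+1}$.
Corollary~\ref{c:continuous} then shows that $v_m$ satisfies
\eqref{e:twopoint}.

Comparing $v_m$ with $g_m$ and using \eqref{e:jensen}, we get
\[
\limsup_{m\to\infty}\int_{B_4}\big(F(\grad v_m)+\kappa|v_m-u|\big)
\le\int_{B_4}F(\grad u).
\]
Since $F$ is superlinear, a subsequence of $(v_m)$ converges weakly in
$W^{1,1}(B_4)$ and almost everywhere to some $\bar u\in u+W^{1,1}_0(B_4)$. The
limit satisfies \eqref{e:twopoint}, and it satisfies \eqref{e:energy} by lower
semicontinuity.
\end{proof}

\section{H\"older continuity}\label{s:holder}

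\begin{proof}[Proof of Theorem~\ref{t:holder}]
We apply \eqref{e:scaling} with $\tau=1$, $S=(M/r)I$ and
$M=1+2\|u\|_{L^\infty(B_{5r}(x_0))}$. This changes only the constant $\Gamma$,
and reduces the theorem to the case where $u$ is a local minimizer in a
neighborhood of $\overline{B_5}$, with $0\le u\le1$ in $B_5$. Increasing $b$
slightly if necessary, we assume that $1<b<1+p/(nq)$.

Since $nq(b-1)<p$, there is an integer $N$ such that
\[
\frac{b^N}p<\frac{b^N-1}{nq(b-1)}=\frac1{nq}\sum_{i=0}^{N-1}b^i .
\]
Given $\mu\ge0$, define $a_0=1$ and $a_{i+1}=b(a_i+\mu)$. For $\mu=0$ we have
$a_i=b^i$. By continuity, we can fix $\mu\in(0,1/q)$ such that
\begin{equation}\label{e:mu}
\frac{a_N}p-\frac1{nq}\sum_{i=0}^{N-1}a_i\le-\mu .
\end{equation}
The numbers $N$, $\mu$ and $a_i$ depend on $n,p,q$ and $b$ only.

Let $t$ be a large integer, and choose $\tau_0=t$ and $\eta=t^{-\mu}$ in
Section~\ref{s:lip}. Then $t^{a_i}\le\tau_i\le Ct^{a_i}$ for $i\le N$, where $C$
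denotes constants independent of $t$. By \eqref{e:pq}, the conditions
\eqref{e:admissible} hold for $t\ge t_0$ with
\[
\rho_i=(2\Gamma)^{-1/q}\,t^{a_i/q},\qquad L=Ct^{a_N/p}.
\]
From \eqref{e:eps} and \eqref{e:mu}, we obtain $\eps\le Ct^{-\mu}$.

Let $\bar u$ be given by Proposition~\ref{p:approx}. The function $\bar u-u$,
extended by zero, is an admissible variation for $u$. Hence \eqref{e:energy}
forces $\bar u=u$. By \eqref{e:twopoint}, for almost every
$(x,y)\in B_1\times B_1$ and all integers $t\ge t_0$,
\[
|u(x)-u(y)|\le C\big(t^{a_N/p}|x-y|+t^{-\mu}\big).
\]
For small $|x-y|$, we take $t$ comparable to $|x-y|^{-1/(\mu+a_N/p)}$. For the
other pairs, we use $0\le u\le1$. This gives
\[
|u(x)-u(y)|\le C|x-y|^\alpha,\qquad\alpha=\frac\mu{\mu+a_N/p}.\qedhere
\]
\end{proof}

\begin{remark}
Superlinearity forces $q>1$, so $\kappa\to\infty$ with $t$ in this proof. Hence
\eqref{e:energy} also gives $\bar u=u$ for large $t$ when $u$ is a
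$\kappa_0$-minimizer for some $\kappa_0$. The theorem therefore extends to
bounded minimizers of $\int(F(\grad u)+fu)$ with $f\in L^\infty$.
\end{remark}

\section{Continuity of quasiminimizers}\label{s:quasi}

When $F$ is even, a linear change of variables makes one sublevel set almost
round. All the constants then become independent of the growth of $F$.

\begin{lemma}[Reduction of oscillation]\label{l:osc}
There are $R\ge4$, $\theta\in(0,1)$ and $r_0\in(0,1)$, depending on $n$ and
$\Lambda$ only, with the following property. Let $F$ be even and satisfy
\eqref{e:H} with $b=1$, and assume that
$\overline{B_R}\subset K_1\subset\overline{B_{\sqrt nR}}$. If $u$ is a
$(1+\theta,\theta)$-quasiminimizer in $B_6$ with $0\le u\le1$, then
$\osc_{B_{r_0}}u\le1/2$.
\end{lemma}

\begin{proof}
In Section~\ref{s:lip}, we take $N=2n$, $\eta=1/(32(2N+1))$ and $\tau_0=2$. Then
$\tau_N$ depends only on $n$ and $\Lambda$. For $R\ge1/\eta$, the conditions
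\eqref{e:admissible} hold with $\rho_i=R$ and $L=\sqrt nR\tau_N$. We have
$\kappa=2/R$ and
\[
\eps=\frac1{32}+C_n\sqrt nR\tau_N\Big(\frac4R\Big)^2 .
\]
We fix $R$ so large that $\eps\le1/16$, and let $\bar u$ be given by
Proposition~\ref{p:approx}. Below, $C$ depends on $n$ and $\Lambda$ only.

We first show that $\bar u$ is close to $u$ in $L^1$. Let $\psi=4|x|-17$. Then
$B_4\subset\{u>\psi\}\subset B_{9/2}$ and $F(\grad\psi)\le1$. Testing with
$-(u-\psi)_+$, we get $\int_{B_4}F(\grad u)\le3|B_5|$. By \eqref{e:energy}, the
same bound holds for $\bar u$. Testing with $\bar u-u$, we then obtain
\[
\kappa\int_{B_4}|\bar u-u|
\le\int_{\{\bar u\ne u\}}\big(F(\grad u)-F(\grad\bar u)\big)
\le\theta\int_{B_4}\big(F(\grad\bar u)+1\big)\le C\theta .
\]

The function $\sigma=\sigma_{\tau_N}$ is even, and $R|x|\le\sigma(x)\le L|x|$.
Let $r_0=1/(32L)$. By \eqref{e:twopoint} and Fubini's theorem, there are
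$y\in B_{r_0}$ and $c\in[0,1]$ such that
\[
|\bar u(x)-c|\le\sigma(x-y)+\frac1{16}\qquad\text{for almost every }x\in B_1 .
\]
Let $W=u-c-\sigma(\cdot-y)-1/8$. The set $\{W>0\}$ is contained in
$B_{1/R}(y)\subset B_1$, and $u-\bar u\ge1/16$ almost everywhere on it. Hence
$|\{W>0\}|\le C\theta$. Since $\grad\sigma\in K_{\tau_N}$ almost everywhere,
testing with $-(W-j)_+$ gives
\[
\int_{\{W>j\}}F(\grad u)\le3\tau_N|\{W>j\}|\qquad\text{for all }j\ge0 .
\]
By \eqref{e:coercive}, $\int_{\{W>j\}}|\grad W|\le5L|\{W>j\}|$.
Lemma~\ref{l:stampacchia} yields $W\le C\theta^{1/n}$, which is at most $1/16$
for small $\theta$. Therefore, almost everywhere in $B_{r_0}$,
\[
u\le c+2Lr_0+\frac18+\frac1{16}=c+\frac14 .
\]
As $F$ is even, the same argument applies to $1-u$, $1-\bar u$ and $1-c$. It
gives $u\ge c-1/4$ in $B_{r_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quasi}]
Let $Q_0=1+\theta$, with $\theta$ and $R$ from Lemma~\ref{l:osc}. Fix
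$x_0\in\Omega$, and let $\omega$ be the limit as $r\to0$ of the essential
oscillation of $u$ in $B_r(x_0)$. It suffices to show that $\omega=0$. If not,
we choose $r$ such that $M=\osc_{B_r(x_0)}u<2\omega$, and let $m$ be the
essential infimum of $u$ in this ball.

For each $\tau\ge1$, John's theorem for the symmetric convex body $K_\tau$
provides an invertible matrix $S$ with
\[
\overline{B_R}\subset S^{-1}K_\tau\subset\overline{B_{\sqrt nR}} .
\]
The sets $K_\tau$ exhaust $\R^n$, so $\|S^{-1}\|\to0$ as $\tau\to\infty$. We
take $\tau$ so large that $6M\|S^{-1}\|<r$ and $\nu/\tau\le\theta$. Then the
functions $\tilde u$ and $\tilde F$ in \eqref{e:scaling} satisfy the assumptions
of Lemma~\ref{l:osc}. The oscillation of $u$ in a neighborhood of $x_0$ is thus
at most $M/2<\omega$, which contradicts the definition of $\omega$.
\end{proof}

\section{A discontinuous quasiminimizer}\label{s:example}

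\begin{proof}[Proof of Proposition~\ref{p:example}]
Fix $\gamma\in(0,1/4)$ with $(1-4\gamma)Q\ge1$, and let $\delta=\gamma^2$. We
write $r=|x|$, $\varrho=(\delta^2x_1^2+x_2^2)^{1/2}$ and
$g(t)=\max(-1,\min(1,t))$. The function
\[
u(x)=g\Big(\frac{x_2}{\delta|x_1|}\Big)+x_2\,\varrho^{\gamma-1}
\]
is bounded in $B_1$ and locally Lipschitz away from the origin. It tends to
$\pm1$ as $x\to0$ in the two sectors $\{\pm x_2>\delta|x_1|\}$. Both terms are
non-decreasing in $x_2$. The first satisfies
$|\partial_1|\le\delta\,\partial_2$. The second satisfies
$\partial_2\ge\gamma\varrho^{\gamma-1}$ and
$|\partial_1|\le\delta\varrho^{\gamma-1}$. So, with $C$ depending on $\gamma$,
\[
|\partial_1u|\le\gamma\,\partial_2u,\qquad
\gamma r^{\gamma-1}\le|\grad u|\le C/r\qquad\text{in }B_1 .
\]
In particular, $u\in W^{1,1}(B_1)$ and
$F(\grad u)\le|\grad u|(\log\frac1r+C)\in L^1(B_1)$.

Let $\psi=(1-2\gamma)x_1\log\frac1r$. The field
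$z=(-\partial_2\psi,\partial_1\psi)$ is divergence free, and
$|z-(1-2\gamma)\log\frac1r\,e_2|\le1$. Since $F^*(z)\le e^{|z|-1}$, we have
$F^*(z)\le r^{2\gamma-1}\le C|\grad u|$. Using
$\partial_2u\ge(1-\gamma)|\grad u|$, we find that, in a sufficiently small disc
$B$ centered at the origin,
\[
z\cdot\grad u-F^*(z)\ge|\grad u|\Big((1-3\gamma)\log\frac1r-C\Big)
\ge(1-4\gamma)F(\grad u).
\]

Let $w\in W^{1,1}(B)$ have compact support, and assume that
$F(\grad u+\grad w)$ is integrable. Then so is $F(\grad w)$, because $F$ is even
and doubling. For the mollifications $w_m$ of $w$, the functions
$|z\cdot\grad w_m|\le F^*(z)+F(\grad w_m)$ are equi-integrable by Jensen's
inequality. Hence $\int z\cdot\grad w=\lim\int z\cdot\grad w_m=0$. We conclude
that
\[
\int_{\{w\ne0\}}F(\grad u+\grad w)
\ge\int_{\{w\ne0\}}\big(z\cdot\grad u-F^*(z)\big)
\ge\frac1Q\int_{\{w\ne0\}}F(\grad u).\qedhere
\]
\end{proof}

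\end{document}
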